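# Tight Approximation Hardness for Resource Scheduling and Shortest Common Supersequence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how well the makespan of $n$ precedence-constrained jobs sharing one resource can be approximated. Das and Sun ruled out the ratios $o((\log t_{\max})^{\alpha})$ and $o((\log n)^{\alpha})$ for an unspecified constant $\alpha>0$, where $t_{\max}$ is the maximum job length. We obtain both the right exponent and the right leading constant.

For every fixed $t_{\max}\ge16$, the ratio $\log_2 t_{\max}-3$ is NP-hard, while $\log_2 t_{\max}+3$ is achievable. The ratio $(1-\varepsilon)\log_2 n$ is impossible unless $\mathrm{NP}\subseteq\mathrm{DTIME}(N^{\mathrm{poly}\log\log N})$, which matches the algorithm of Augustine, Banerjee and Irani.

The same method shows that the shortest common supersequence problem over $k\ge2$ letters is NP-hard to approximate within $k-\varepsilon$. The trivial $k$-approximation is therefore optimal.

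## 1 Introduction

Resource scheduling with precedence constraints goes back to Garey and Graham [8]. Jobs compete for a reusable resource, some jobs must wait for others, and all of them should finish as early as possible.

For one resource, Augustine, Banerjee and Irani [2] gave an approximation ratio of $\log n+O(1)$. (Throughout, $\log$ has base 2.) Das and Sun [6] gave an $O(\log t_{\max})$ ratio and the first superconstant hardness results. For some $\alpha>0$, they excluded $o((\log t_{\max})^\alpha)$ unless P = NP, and $o((\log n)^\alpha)$ unless NP has quasi-polynomial-time algorithms. They also showed that an $o(\log t_{\max})$ ratio would improve the approximation of the *shortest common supersequence* (SCS) problem, which they identified as a long-standing question.

**This paper.** We close the gap for scheduling in both parameters, and we settle the question about SCS.

**Problem definition.** There is one resource, with budget 1. Job $v$ has an integer length $t_v\in[0,t_{\max}]$ and a rational requirement $r_v\in[0,1]$, written in binary. Jobs run without preemption. If $u\prec v$, then $v$ cannot start until $u$ ends. The jobs running at any moment may require at most 1 in total. The objective is the makespan.

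As in [6], length 0 is allowed. Several such jobs can run one after another at a single instant. Each must fit beside the jobs that start before that instant and end after it.

In SCS we are given strings over $\{1,\dots,k\}$ and seek a shortest string containing each of them as a subsequence. Repeating $12\cdots k$ once per symbol of the longest input gives a $k$-approximation.

**Our contribution.**

- **(Maximum job length.) [Sections 4 and 6]** We locate the threshold up to an additive constant.

  **Theorem 1.1.** *For every fixed integer $t\ge16$, resource scheduling with $t_{\max}\le t$ is NP-hard to approximate within $\log t-3$. It has a polynomial-time $(\log t+3)$-approximation.*

- **(Number of jobs.) [Section 4]** Theorem 1.1, like its counterpart in [6], uses jobs of length 0. The next theorem does not, and its complexity assumption is weaker than the quasi-polynomial one of [6].

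  **Theorem 1.2.** *Fix $\varepsilon>0$. Unless $\mathrm{NP}\subseteq\mathrm{DTIME}(N^{(\log\log N)^{O(1)}})$, resource scheduling has no polynomial-time $(1-\varepsilon)\log\max\{n,t_{\max}\}$-approximation, even when all lengths are positive. The same holds for strip packing with precedence constraints.*

- **(Supersequences.) [Section 5]** We find the threshold for every alphabet size.

  **Theorem 1.3.** *For every $k\ge2$ and $\varepsilon>0$, SCS over $k$ letters is NP-hard to approximate within $k-\varepsilon$.*

- **(Simple instances.) [Section 5]** Theorems 1.1 and 1.2 use exponentially small requirements. We can avoid these at the price of a factor $\ln2$.

  **Theorem 1.4.** *Fix $\varepsilon>0$. Consider instances whose precedence graph consists of $s$ disjoint paths and whose requirements all lie in $\{1/s,1\}$. For every sufficiently large fixed $t$, the ratio $(1-\varepsilon)\ln t$ is NP-hard when $t_{\max}\le t$. With positive lengths, no polynomial-time algorithm has ratio $(1-\varepsilon)\ln n$ unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\mathrm{polylog}\,N})$.*

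### 1.1 Technical Overview

**Why the exponent was lost.** The reduction in [6] starts from a product construction of Bhatia, Khuller and Naor [3]. Each product multiplies the gap by one constant and the alphabet size by a larger one. Every letter then needs its own scale of job lengths, so the gap ends up as a small power of $\log t_{\max}$.

**A toolbox that ignores the alphabet size.** We give the supersequence *stars*, which match every letter. Stars model progress that can be made without understanding the instance, such as writing $12\cdots k$. A list of strings is *resistant* if ordinary letters are almost useless for reducing the number of stars. We show that it is hard to distinguish a list with an ordinary supersequence of length about $\lambda$ from one that needs about $\lambda$ stars, even with the help of many times $\lambda$ letters.

**Creating resistant lists.** From Max-Cut we obtain sets that either can be shifted to have a tiny union, or cover almost everything under all shifts. We write each set as sparse marks on a periodic string. The resulting gap is small, but the loss in the YES case is much smaller. A high power therefore has a large gap and almost no loss.

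**Ladders.** We replace each letter by a gadget called a *ladder*. Any number of ladders with the same letter can run together in time $t$. A ladder that is constantly interrupted by larger letters needs time about $t\log t$. Only the largest letter active in a short period escapes interruption. A schedule thus behaves like a word with few letters in which each star costs $t\log t$.

### 1.2 Related Work

**Scheduling.** Logarithmic ratios are optimal in the online setting [6, 14]. Those lower bounds rely on hidden jobs and do not apply offline. For an unbounded number of resources, hardness follows from job shops [12] and from unique-machine precedence scheduling [10]. Using short, resource-hungry jobs as barriers is the idea behind the *chains* of Das and Sun [6]. Our ladders build on it, and Theorem 1.4 sharpens their reduction from SCS.

**Supersequences and codes.** Gap amplification by products of strings is due to Jiang and Li [11] and to Bhatia, Khuller and Naor [3]. What we add is the analysis with stars and a base instance with negligible loss. Theorem 1.3 also uses codes that are list-decodable from almost $k-1$ insertions per symbol. Guruswami, Haeupler and Shahrasbi [9] constructed positive-rate codes with this resilience. Con, Doron and Ribeiro [5] analysed Markov-chain random codes for insertions. We use the latter idea and prove the version we need.

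## 2 Resistant Lists: a Toolbox for Tight Lower Bounds

**What is a resistant list?** A *wild word* $z$ consists of letters and stars. Let $\mathrm{let}(z)$ and $\mathrm{st}(z)$ count the two kinds of symbols, and let $z_I$ be the part of $z$ in an interval $I$ of positions. We write $x\sqsubseteq z$ if $x$ is a subsequence of $z$ when each star may stand for any one letter. The string $x^{[m]}$ is $x$ with each symbol repeated $m$ times.

For a nonempty string $x$ and a positive integer $\mu$, define the *saving*

$$\Phi(x,\mu,z)=\max_{\mathcal I}\sum_{I\in\mathcal I}\bigl(\mu-\mathrm{st}(z_I)\bigr).$$

Here $\mathcal I$ ranges over families of disjoint intervals such that $x\sqsubseteq z_I$ for all $I\in\mathcal I$. The empty family is allowed. Lists may contain repetitions, and averages over lists are uniform.

**Definition 2.1.** Let $\lambda$ be a positive integer. A list $X$ of nonempty strings is *$(\lambda,\beta)$-resistant* if, for every integer $m\ge1$ and every wild word $z$,

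$$\mathbb E_{x\in X}\,\Phi(x^{[m]},\lambda m,z)\le\beta\,\mathrm{let}(z).$$

### 2.1 Useful Properties of Resistant Lists

Taking all of $z$ as a single interval gives the form in which we will apply resistance.

**Property 2.2.** *If $X$ is $(\lambda,\beta)$-resistant and $x^{[m]}\sqsubseteq z$ for all $x\in X$, then $\mathrm{st}(z)+\beta\,\mathrm{let}(z)\ge\lambda m$.*

For a letter $a$ and a string $y$, put $a\otimes y=(a,y_1)(a,y_2)\cdots$. Let $x\otimes y$ be the concatenation of $x_1\otimes y,\ x_2\otimes y,\dots$. Let $X\otimes Y$ list the strings $x\otimes y$ for $x\in X$ and $y\in Y$. If $w$ and $w'$ are common supersequences of $X$ and $Y$, then $w\otimes w'$ is one of $X\otimes Y$.

**Lemma 2.3.** *If $X$ is $(\lambda,\beta)$-resistant and $Y$ is $(\lambda',\beta')$-resistant, then $X\otimes Y$ is $(\lambda\lambda',\beta\beta')$-resistant.*

*Proof.* Fix $m$ and $z$, and put $\mu=\lambda'm$. For each $y\in Y$ we build a wild word $z^y$ over the alphabet of $X$. For each letter $a$ let

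$$F_a(i)=\Phi\bigl((a\otimes y)^{[m]},\mu,z_{[1,i]}\bigr),\qquad F_a(0)=0.$$

This function is nondecreasing. Replace position $i$ of $z$ by $F_a(i)-F_a(i-1)$ copies of each letter $a$, followed by a star if $z_i$ is a star. The result is $z^y$.

Only stars and letters of the form $(a,\cdot)$ affect $F_a$. Apply the resistance of $Y$ to the subword formed by those symbols, and sum over $a$. This gives

$$\mathbb E_y\,\mathrm{let}(z^y)\le\beta'\,\mathrm{let}(z).$$

If $(a\otimes y)^{[m]}\sqsubseteq z_{[i,j]}$, then $F_a(j)\ge F_a(i-1)+\mu-\mathrm{st}(z_{[i,j]})$. So the image of $[i,j]$ in $z^y$ has at least $\mu$ symbols that are $a$ or a star. It follows that the image of any interval containing $(x\otimes y)^{[m]}$ contains $x^{[\mu]}$. Taking images preserves disjointness and the number of stars. Hence

$$\Phi\bigl((x\otimes y)^{[m]},\lambda\mu,z\bigr)\le\Phi\bigl(x^{[\mu]},\lambda\mu,z^y\bigr).$$

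The average of the right side over $x$ is at most $\beta\,\mathrm{let}(z^y)$. Averaging over $y$ finishes the proof. ∎

## 3 Hardness of Recognizing Resistant Lists

Our only hardness input is a standard consequence of the PCP theorem [1, 13]. There are rational constants $0<c_0<c_1\le1$ for which it is NP-hard to distinguish graphs $(V,E)$ with a cut of size at least $c_1|E|$ (YES) from graphs whose cuts all have size at most $c_0|E|$ (NO). Let $N$ denote the size of the graph.

This section proves the following theorem.

**Theorem 3.1.** *Given such a graph and integers $G\ge2$ and $1/\gamma\ge2$, one can compute a list $X$ and a positive integer $\lambda$ in time $N^{(\gamma^{-1}\log G)^{O(1)}}$ such that:*

- *in the YES case, $X$ has a common supersequence of length at most $(1+\gamma)\lambda$;*
- *in the NO case, $X$ is $(\lambda,1/G)$-resistant.*

### 3.1 Stage 1: Creating Sets with a Small or a Large Union

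For a set $S\subseteq\mathbb Z_D\times I$, the *shift* $S+\tau$ adds $\tau$ to every first coordinate. We call the members of $I$ *items*. The density $\mathrm{dens}(S)$ is $|S|/(D|I|)$.

**Lemma 3.2.** *Let $1/\sigma\ge2$ be an integer. In time $N^{\sigma^{-O(1)}}$ one can compute a list $(S_p)_{p\in P}$ of subsets of $\mathbb Z_D\times\{0,\dots,M-1\}$, with $1/\sigma\le D\le\sigma^{-O(1)}$, such that:*

- *in the YES case, there are shifts $\tau_p$ for which $\bigcup_{p\in P}(S_p+\tau_p)$ has density at most $\sigma$;*
- *in the NO case, $\bigcup_{p\in P'}(S_p+\tau_p)$ has density at least $1-\sigma$ for all shifts and all $P'\subseteq P$ with $|P'|\ge|P|/2$.*

*Proof.* For a given list of sets, let $\mathrm{hit}(T)$ be the fraction of its members that have a shift contained in $T$.

**Step 1: A constant gap.** Fix an even $q\ge4$ with $1/(q-1)<c_1-c_0$. By taking disjoint copies of the graph, assume that $q-1$ divides $|E|$. The item set $I$ consists of both orientations of every edge, together with $|E|/(q-1)$ padding items. Put $\Omega=\mathbb Z_q\times I$. For a vertex $v$, the set $R_v$ contains

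- $(0,e)$ for each arc $e$ leaving $v$;
- $(1,e)$ for each arc $e$ entering $v$;
- $(o,e)$ for each padding item $e$ and each $0\le o\le q-2$.

The list $\mathcal R$ contains $\deg(v)$ copies of $R_v$. Define constants $\alpha<\alpha'<1$ by

$$\alpha=\Bigl(5-c_1+\frac1{q-1}\Bigr)\frac{|E|}{|\Omega|},\qquad \alpha'=(5-c_0)\frac{|E|}{|\Omega|}.$$

In $\bigcup_v(R_v+\tau_v)$, the two arcs of an edge $uv$ contribute three elements if $\tau_u-\tau_v\equiv\pm1$, and four otherwise. In the YES case, the cut therefore gives shifts in $\{0,1\}$ whose union has density at most $\alpha$. No first coordinate wraps around under these shifts.

In the NO case, we claim that every $T\subseteq\Omega$ satisfies

$$\mathrm{dens}(T)\ge\alpha'\,\mathrm{hit}(T).\tag{1}$$

Assume $\mathrm{hit}(T)>0$. Shift each $R_v$ into $T$ if possible, and by 0 otherwise. The parities of the shifts define a cut, so the union has at least $(4-c_0)|E|$ elements on arcs. The sets that do not fit in $T$ account for at most $4(1-\mathrm{hit}(T))|E|$ of these. Moreover, $T$ has at least $|E|$ padding elements. Thus

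$$|T|\ge(1-c_0+4\,\mathrm{hit}(T))|E|\ge(5-c_0)\,\mathrm{hit}(T)|E|,$$

which is (1).

**Step 2: A large ratio.** Identify $\Omega^h$ with $\mathbb Z_{q^h}\times I^h$ by reading the $h$ residues as base-$q$ digits, least significant first. Let $\mathcal R^h$ list all Cartesian products of $h$ members of $\mathcal R$. In the YES case, shifting digit by digit creates no carries. The union then has density at most $\alpha^h$.

In the NO case, we show by induction that $\mathrm{dens}(T)\ge\alpha'^h\,\mathrm{hit}(T)$ for all $T\subseteq\Omega^h$. For $\omega\in\Omega$, let $T_\omega\subseteq\Omega^{h-1}$ be the fibre of $T$ over $\omega$. For $R'\in\mathcal R^{h-1}$, let $Q_{R'}$ be the set of $\omega$ such that $T_\omega$ contains a shift of $R'$.

Suppose $(R\times R')+\tau\subseteq T$. Over each point of $R+(\tau\bmod q)$, the fibre of the left side is a shift of $R'$, by an amount that depends on the carry. Hence $R+(\tau\bmod q)\subseteq Q_{R'}$. This shows that $\mathbb E_{R'}\mathrm{hit}(Q_{R'})\ge\mathrm{hit}(T)$. By induction and (1),

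$$\mathrm{dens}(T)\ge\alpha'^{h-1}\,\mathbb E_\omega\mathrm{hit}(T_\omega)=\alpha'^{h-1}\,\mathbb E_{R'}\mathrm{dens}(Q_{R'})\ge\alpha'^h\,\mathrm{hit}(T).$$

**Step 3: Densities near 0 and 1.** Choose $h=O(\log(1/\sigma))$ so that $D=q^h\ge1/\sigma$ and $(\alpha/\alpha')^h\le\sigma^2/3$. Put $g=\lceil2/(\sigma\alpha'^h)\rceil$. The new items are the $g$-tuples of points of $\Omega^h$. For $T\subseteq\Omega^h$ define

$$T^\vee=\{(o,(\omega_1,\dots,\omega_g)):\ o\in\mathbb Z_D,\ \omega_j+o\in T\text{ for some }j\}.$$

This operation commutes with unions and shifts, and $\mathrm{dens}(T^\vee)=1-(1-\mathrm{dens}(T))^g$.

Output the sets $R^\vee$ for $R\in\mathcal R^h$. The YES density is at most $g\alpha^h\le\sigma$. The NO density is at least $1-(1-\alpha'^h/2)^g\ge1-\sigma$. The time bound follows from $hg=\sigma^{-O(1)}$. ∎

### 3.2 Stage 2: Writing the Sets on a Clock

Take the sets of Lemma 3.2 and put

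$$B=32D,\qquad K=MB,\qquad r=B/\sigma,\qquad\lambda_1=(r-1)DK.$$

A *lap* is the string $0,1,\dots,K-1$ of $K$ distinct *clock letters*. The string $x_0$ consists of $rD$ laps, with symbols indexed from 0.

*Site* $\nu$ is the place just before symbol $\nu B$. Its *label* is $(\lfloor\nu/M\rfloor\bmod D,\ \nu\bmod M)$. To *mark* a site is to insert three copies of a new letter $\sharp$ there. For $p\in P$, obtain $x_p$ from $x_0$ by marking every site whose label lies in $S_p$. The list $X_1$ consists of the strings $x_p$ and $|P|$ copies of $x_0$.

**Lemma 3.3.**

***Part 1:*** *In the YES case, $X_1$ has a common supersequence of length at most $(1+6/r)\lambda_1$.*

***Part 2:*** *In the NO case, $X_1$ is $\bigl(\lambda_1,1-\frac1{6B}\bigr)$-resistant.*

**Proof of Part 1.** Take the promised shifts, with $0\le\tau_p<D$. Write $(r+1)D$ laps and mark every site with label in $\bigcup_p(S_p+\tau_p)$. This string contains $x_0$, and it contains $x_p$ after the first $\tau_p$ laps. Its length is at most $(r+1)DK(1+3/r)$. Since $r\ge9$, this is at most $(1+6/r)\lambda_1$. ∎

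**Proof of Part 2.** Fix $m$ and a wild word $z$. Put $H=DKm$ and $\kappa=Km/8$. Then $\kappa$ is an integer, $\kappa\ge4m$, and $H=8D\kappa$.

For each $p\in P\cup\{0\}$, choose a family of intervals attaining $\Phi(x_p^{[m]},\lambda_1m,z)$, and let $f_p$ be its size. In each interval, embed $x_p^{[m]}$ greedily from the left, and trim the interval to end where the embedding ends. Trimming cannot decrease the saving. Every star in the interval is now used by the embedding.

Let $u_p$ count the letters of $z$ that none of these embeddings of $x_p^{[m]}$ uses, and put $\Lambda_p=u_p+Hf_p$. Each embedding uses at least $rH$ positions, and $\lambda_1m=(r-1)H$. Hence

$$\Phi(x_p^{[m]},\lambda_1m,z)\le\mathrm{let}(z)-\Lambda_p.$$

Half of $X_1$ consists of copies of $x_0$, so it suffices to prove

$$\mathrm{let}(z)\le3B\bigl(\Lambda_0+\mathbb E_{p\in P}\Lambda_p\bigr).\tag{2}$$

**Cutting the word into windows.** Call a non-star position *good* if an embedding of $x_0^{[m]}$ uses it, and *spare* otherwise. Cut each interval of $x_0^{[m]}$ into $r$ consecutive *windows*, each with exactly $H$ positions used by its embedding. For a window $J$, let $g(J)$ and $u(J)$ count its good and spare positions.

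Call $p\in P$ *faithful* in $J$ if no interval of $p$ has an endpoint in $J$ and $p$ leaves at most $\kappa$ letters of $J$ unused.

**Claim 3.4.** *If at least half of $P$ is faithful in $J$, then $g(J)\le3\sigma H+2B\,u(J)$.*

We first deduce (2) from the claim. Each $p$ is unfaithful in at most $2f_p+u_p/\kappa$ windows. So the claim applies to all but at most $2\,\mathbb E_p[2f_p+u_p/\kappa]$ windows. Those windows contain at most

$$\mathbb E_p[4Hf_p+16Du_p]\le B\,\mathbb E_p\Lambda_p$$

good positions. There are $rf_0$ windows in all, and $\sigma r=B$. Therefore

$$\mathrm{let}(z)=u_0+\sum_Jg(J)\le(1+2B)u_0+3BHf_0+B\,\mathbb E_p\Lambda_p,$$

which gives (2).

*Proof of Claim 3.4.* The claim is immediate if $u(J)>\kappa$ or $g(J)\le2\kappa$, so assume neither holds. Let $v^*$ be the $(\kappa+1)$-st good position of $J$ from the left, and $w^*$ the $(\kappa+1)$-st from the right. Number the positions of $J$ used by $x_0^{[m]}$ as $0,\dots,H-1$, and write $y(v)$ for the number of position $v$.

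**Each faithful string has a single shift.** Fix a faithful $p$, and call a good position of $J$ *shared* if $p$ uses it. There is a shared position at or before $v^*$, and one at or after $w^*$. In particular, $J$ lies inside one interval of $p$. Both embeddings thus use every star of $J$.

Number the clock symbols of $x_p^{[m]}$ from 0, skipping the copies of $\sharp$. For a shared position $v$, let $y_p(v)$ be the number of the symbol embedded there. Both embeddings read the same letter at $v$, so some integer $\tau(v)$ satisfies

$$\lfloor y(v)/m\rfloor=\lfloor y_p(v)/m\rfloor+\tau(v)K.\tag{3}$$

The *lag* $y(v)-y_p(v)$ therefore differs from $\tau(v)Km$ by less than $m$.

Let $v<w$ be consecutive shared positions. Strictly between them, let $g(v,w)$ count the good positions, let $u'$ count the spare positions used by $p$, and let $j$ count the marked sites that $p$ passes. Stars advance both embeddings equally. So from $v$ to $w$ the lag changes by exactly

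$$g(v,w)+3mj-u'.\tag{4}$$

We have $g(v,w)\le\kappa$ and $u'\le\kappa$. Also $y_p(w)-y_p(v)\le H+\kappa\le9D\kappa$. Sites are $Bm$ clock symbols apart, so $3mj\le27D\kappa/B+3m\le\kappa+3m$. It follows that

$$|\tau(w)-\tau(v)|\,Km\le2\kappa+5m<Km.$$

Hence $\tau$ takes a single value $\tau_p$ on all shared positions, and (4) is less than $2m$. In particular,

$$j\ge1\quad\Longrightarrow\quad u'\ge g(v,w)+m.\tag{5}$$

**Almost every site is paid for by spare positions.** Say that a pair $v\le w$ of good positions of $J$ *spans* site $\nu$ if $y(v)<\nu Bm\le y(w)$. Call the pair *paid* if at least $g(v,w)+m$ spare positions lie between $v$ and $w$.

Let $T$ be the set of sites $0\le\nu<DM$ whose label lies in $S_p+\tau_p$ for some faithful $p$. By Lemma 3.2, at most $\sigma DM$ of these $DM$ sites lie outside $T$.

Suppose $(v^*,w^*)$ spans a site $\nu\in T$, and let $p$ witness that $\nu\in T$. Some two consecutive shared positions of $p$ span $\nu$. By (3), $p$ passes its own site $\nu-\tau_pM$ between them, and this site is marked in $x_p$. By (5), the pair is paid.

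Choose a minimal family $\mathcal F$ of paid pairs that together span all such sites. No position lies strictly inside three of its pairs. Otherwise, among those three, a pair with the leftmost start and a pair with the rightmost end would make another one redundant. Therefore

$$\sum_{(v,w)\in\mathcal F}\bigl(g(v,w)+m\bigr)\le2u(J).\tag{6}$$

**Counting the good positions.** Assign a good position $i$ to *block* $\lfloor y(i)/(Bm)\rfloor$. At most $2\kappa+Bm\le2H/D\le2\sigma H$ good positions lie outside $[v^*,w^*]$ or in the block of $v^*$. At most $\sigma DM\cdot Bm=\sigma H$ lie in blocks $\nu\notin T$.

For any other good position $i$, its block number $\nu$ belongs to $T$ and is spanned by $(v^*,w^*)$. So some $(v,w)\in\mathcal F$ spans $\nu$. Then either $v<i<w$, or $i$ lies in the block of $w$. By (6), the number of such positions is at most

$$\sum_{(v,w)\in\mathcal F}\bigl(g(v,w)+Bm\bigr)\le2B\,u(J).$$

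This proves the claim, and with it Part 2. ∎

**Proof of Theorem 3.1.** Set $1/\sigma=72\lceil\log G\rceil/\gamma$. Let $X$ be the product of $j=6B\lceil\log G\rceil$ copies of $X_1$, and let $\lambda=\lambda_1^j$.

In the NO case, Lemma 2.3 gives $(\lambda,\beta)$-resistance with $\beta=(1-\frac1{6B})^j\le1/G$. In the YES case, there is a common supersequence of length at most

$$(1+6/r)^j\lambda\le e^{36\sigma\lceil\log G\rceil}\lambda=e^{\gamma/2}\lambda\le(1+\gamma)\lambda.$$

The time bound holds because $j=\sigma^{-O(1)}$. ∎

## 4 Tight Hardness of Approximation for Resource Scheduling

In this section we prove the hardness part of Theorem 1.1 and all of Theorem 1.2.

### 4.1 Reduction from Resistant Lists to Resource Scheduling

Let $X$ be a list of $s$ strings, with letters numbered $1,\dots,A$. The reduction has integer parameters $b\ge16$, $h\ge1$, $F\ge1$ and $\phi\in\{0,1\}$. Put $t=b^h$.

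**What is a ladder?** For $0\le e<h$, cut $[0,t]$ into intervals of length $b^{e+1}$, called *level-$e$ panels*. The *ticks* of such a panel are the $b+1$ multiples of $b^e$ in it. A *ladder* has two kinds of jobs:

- *posts* $w_0,\dots,w_t$, each of length $\phi$;
- for each panel and each pair $x<y$ of its ticks, a *skinny* job of length $F(y-x)$ that follows $w_x$ and precedes $w_y$.

There are at most $2t/b$ panels, so a ladder has at most $2bt$ jobs.

**Creating the scheduling instance.** Create one ladder for every symbol of every string in $X$. Within a string, the last post of each ladder precedes the first post of the next. Let $n$ be the total number of jobs, and put $\rho_a=(2n)^{-a}$. In a ladder with letter $a$, skinny jobs require $\rho_a$ and posts require $1-n\rho_a$. This choice gives the following property.

**Property 4.1.** *A post with letter $a$ fits beside all skinny jobs with letter $a$ together. A post with a letter larger than $a$ does not fit beside even one of them.*

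**Lemma 4.2.** *Put $\Gamma=\log b-2$ and $m=\lfloor\Gamma ht\rfloor$.*

***Part 1:*** *A common supersequence of $X$ of length $L$ gives a schedule of makespan at most $Lt(F+2\phi s)$.*

***Part 2:*** *A schedule of makespan $T$ gives a wild word $z$ such that $\mathrm{st}(z)\le T/F$, $\mathrm{let}(z)\le6hb^2\,\mathrm{st}(z)$, and $x^{[m]}\sqsubseteq z$ for all $x\in X$.*

For Part 2 we need a form of the standard bound on the path length of a binary tree.

**Lemma 4.3.** *Let $q_1,\dots,q_b\ge0$. Suppose that, for every $j\ge1$, any $j$ consecutive terms include one of value at least $j$. Then $\sum_i q_i\ge(b+1)\log(b+1)-b$.*

*Proof.* We use induction on $b\ge0$, the empty case being trivial. Some term is at least $b$. Let $b_1$ terms precede it and $b_2$ follow it, so that $b_1+b_2=b-1$. By induction and the convexity of $x\log x$, the sum is at least

$$b+\sum_{i=1,2}(b_i+1)\log(b_i+1)-(b-1)\ge1+(b+1)\log\frac{b+1}2,$$

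which equals the stated bound. ∎

**Proof of Part 1 of Lemma 4.2 (supersequence → schedule).** Use one epoch per symbol of the supersequence. In an epoch for letter $a$, every string whose next ladder has letter $a$ runs that ladder.

Put $\Delta=F+\phi s$, and measure time from the start of the epoch. The at most $s$ copies of $w_x$ run one after another during $[x\Delta,x\Delta+\phi s]$. A skinny job with ticks $x<y$ starts at $x\Delta+\phi s$ and ends by $y\Delta$. This is feasible by Property 4.1. The epoch lasts $t\Delta+\phi s\le t(F+2\phi s)$. ∎

**Proof of Part 2 of Lemma 4.2 (schedule → wild word).** Measure time in units of $F$. A *level-$e$ cell* is a time interval $[jb^e,(j+1)b^e)$ with $j$ an integer. Its *leader* is the largest letter of a post that starts in it, if there is such a post.

**Creating the word.** For each unit cell $[j,j+1)$ with $0\le j<\lfloor T/F\rfloor$, create a piece consisting of one star. Next consider each cell of each level $e<h$ that has a leader $a$. Add $2b^2$ copies of $a$ to the piece of every unit cell inside it or inside one of its two level-$e$ neighbours.

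Let $z$ be the concatenation of the pieces in time order. Each piece receives at most $6hb^2$ letters, so both size bounds hold.

Fix a ladder with letter $a$, and let $\tau_x$ be the start time of its post $w_x$. The skinny jobs force $\tau_y-\tau_x\ge y-x$ for $x<y$. Assign to this ladder the pieces $\lfloor\tau_0\rfloor,\dots,\lfloor\tau_t\rfloor-1$. There are at least $t$ of them, and successive ladders of a string receive disjoint ranges in the correct order. It remains to show that these pieces contain at least $m$ symbols that are $a$ or a star.

Call the start time of a post with letter larger than $a$ a *barrier*. The barriers cut $[\tau_0,\tau_t]$ into closed *gaps* of positive length. By Property 4.1, each skinny job of our ladder runs within one gap.

Call a level-$e$ panel *blocked* if, for each of its ticks $x$, the level-$e$ cell of $\tau_x$ contains a barrier. Note that distinct multiples $x$ of $b^e$ have their times $\tau_x$ in distinct level-$e$ cells.

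**Blocked panels give stars.** Define the *level-$e$ share* of a gap of length $q$ as $\min\{q,b^{e+1}\}-\min\{q,b^e\}$. The shares of a gap are nonnegative and sum to at most its length.

Take a blocked level-$e$ panel with ticks $x_0<\dots<x_b$. Let $\beta_i$ be the first barrier in the level-$e$ cell of $\tau_{x_i}$. Then $\beta_0<\dots<\beta_b$ and $|\beta_i-\tau_{x_i}|<b^e$.

The skinny job with ticks $x_i<x_j$ runs inside $[\tau_{x_i},\tau_{x_j}]$ and has length $(j-i)b^e\ge b^e$. So it ends after $\beta_i$ and starts before $\beta_j$. It crosses no barrier, and hence its gap lies in $[\beta_{l-1},\beta_l]$ for some $i<l\le j$.

Let $q_l$ be the length of the longest gap in $[\beta_{l-1},\beta_l]$, or 0 if there is none. We have shown that the numbers $\min\{q_l/b^e,b\}$ satisfy the hypothesis of Lemma 4.3. The gaps in $[\beta_0,\beta_b]$ therefore have total level-$e$ share at least

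$$b^e\bigl((b+1)\log(b+1)-2b\bigr)\ge\Gamma b^{e+1}.$$

For different blocked panels of one level, the ranges $[\beta_0,\beta_b]$ have disjoint interiors. So $\tau_t-\tau_0$ is at least $\Gamma$ times the total length of the blocked panels of all levels. The ladder's pieces contain more than $\tau_t-\tau_0-1$ stars.

**Unblocked panels give letters.** An unblocked level-$e$ panel has a tick $x$ such that the level-$e$ cell of $\tau_x$ has leader $a$. This cell adds copies of $a$ to every piece within distance $b^e$ of $\lfloor\tau_x\rfloor$. At least $b^e$ of those pieces belong to our ladder. The cell thus supplies at least $2b^{e+2}\ge2\Gamma b^{e+1}$ copies.

A tick belongs to at most two level-$e$ panels, so each cell is used for at most two panels. The number of copies of $a$ is therefore at least $\Gamma$ times the total length of the unblocked panels.

All panels together have length $ht$. The number of usable symbols is thus an integer greater than $\Gamma ht-1$, and so it is at least $m$. ∎

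### 4.2 Choosing the Parameters

Apply Theorem 3.1 with $G=6hb^2/\gamma$, and then the reduction above. In the YES case, the optimal makespan is at most $(1+\gamma)\lambda t(F+2\phi s)$. In the NO case, Part 2 and Property 2.2 give $(1+\gamma)T/F\ge\lambda m$ for every schedule. The ratio of the two bounds is at least

$$\frac{h(\log b-2)-1/t}{(1+\gamma)^2(1+2\phi s/F)}.\tag{7}$$

**Proof of the hardness in Theorem 1.1.** Take $h=1$, $b=t$, $F=1$ and $\phi=0$. The maximum job length is $t$. For a small enough constant $\gamma$, (7) exceeds $\log t-3$. Since $G$ is a constant, the reduction takes polynomial time. ∎

**Proof of Theorem 1.2.** Fix $b$ and $\gamma$ so that $(1-2/\log b)/(1+\gamma)^3>1-\varepsilon$. Take $\phi=1$ and $F=2s/\gamma$.

Let $S$ be the total length of the strings in $X$. By Theorem 3.1, there is a constant $C$ such that, for large $h$, both $S$ and the time to compute $X$ are at most $N^{(\log h)^C}$. Choose

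$$h=\lceil\log N\,(\log\log N)^{C+1}\rceil.$$

Then $\log S=o(h)$. Since $t\le n\le2btS$ and $t_{\max}=Ft$, we get

$$\log\max\{n,t_{\max}\}=(1+o(1))\,h\log b.$$

For large $N$, (7) therefore exceeds $(1-\varepsilon)\log\max\{n,t_{\max}\}$. Each requirement has $O(S\log n)$ bits, so the whole reduction takes time $N^{(\log\log N)^{O(1)}}$.

For strip packing, read requirements as widths and lengths as heights. Every packing is a schedule, so the NO bound remains valid. The YES schedule is a packing: place the posts at the left edge, and give each skinny job of an epoch its own column in the remaining width $n\rho_a$. ∎

## 5 Tight Hardness for the Shortest Common Supersequence Problem

In this section we prove Theorems 1.3 and 1.4. Fix an integer $1/\gamma\ge5$. Hidden constants may depend on $\gamma$.

### 5.1 Reducing the Alphabet

**Lemma 5.1.** *For every $k\ge2$ there is an integer $Q=O(k\log k)$ with the following property. Given $A\ge2$, one can construct in time $A^{O(k\log k)}$ strings $c_1,\dots,c_A\in\{1,\dots,k\}^\ell$, with $\ell=O(\log A)$ and $\gamma\ell$ an integer, such that every string of length at most $w=(1-3\gamma)k\ell$ contains $c_a$ as a subsequence for at most $Q$ indices $a$.*

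*Proof.* Generate an infinite sequence of independent runs. Each run repeats a uniformly random letter, and ends after each symbol with probability $\gamma$. Let $y$ consist of the first $\ell$ symbols.

Fix a string $z$ of length $w$. Extend it by repeating $12\cdots k$, and embed the runs greedily. Condition on the earlier runs, and let $n_a$ count the letter $a$ among the next $i$ positions. By convexity, the next run consumes more than $i$ positions with probability

$$\frac1k\sum_a(1-\gamma)^{n_a}\ge(1-\gamma)^{i/k}.$$

Its consumption therefore stochastically dominates a geometric variable with success probability

$$\pi=1-(1-\gamma)^{1/k}\le\frac{\gamma}{(1-\gamma)k}.$$

Put $j=\lceil(1-\gamma)\gamma\ell\rceil$, so that $w\pi\le(1-\gamma)j$. If $y\sqsubseteq z$, then either fewer than $j$ runs end within $y$, or the first $j$ runs consume at most $w$ positions. Chernoff bounds give

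$$\Pr[y\sqsubseteq z]\le\Pr[\mathrm{Bin}(\ell,\gamma)<j]+\Pr[\mathrm{Bin}(w,\pi)\ge j]\le2e^{-\gamma^3\ell/4}.$$

Choose $\ell=O(\log A)$, a multiple of $1/\gamma$, so that this is at most $A^{-2}$.

Now pick the strings $c_a$ one at a time. Let $\mathrm{cnt}(z)$ count those chosen so far that $z$ contains, and consider the potential $\sum_{|z|=w}A^{\mathrm{cnt}(z)}$. Adding a random $y$ multiplies the potential by at most $1+1/A$ in expectation. Exhaustive search finds a string that does at least as well.

The final potential is at most $e\,k^w$. Hence $\mathrm{cnt}(z)\le(1+w\ln k)/\ln A=O(k\log k)$ for every $z$. The search takes time $k^{w+\ell}\,\mathrm{poly}(A,k)=A^{O(k\log k)}$. ∎

**Lemma 5.2.** *Given the graph and $k\ge2$, one can compute in time $N^{k(\log2k)^{O(1)}}$ an SCS instance over $k$ letters, of total length $N^{(\log2k)^{O(1)}}$, and a number $L$. The optimum is at most $L$ in the YES case and at least $\frac{1-4\gamma}{(1+\gamma)^2}kL$ in the NO case.*

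*Proof.* Apply Theorem 3.1 with $G=kQ/\gamma^2$. This is possible because $Q$ does not depend on the alphabet of $X$. Replace each letter $a$ by $c_a$. In the YES case, the optimum is at most $L=(1+\gamma)\lambda\ell$.

In the NO case, let $z$ be a common supersequence, with positions indexed from 0. Consider the windows of length $w$ that start at multiples of $\gamma k\ell$, truncated at the end of $z$. Each position lies in at most $1/\gamma$ windows. Each interval of length at most $m=(1-4\gamma)k\ell$ lies inside some window.

Form a wild word $z'$ by replacing each position with one star and $k$ copies of every $a$ such that some window through that position contains $c_a$. Then $\mathrm{st}(z')=|z|$ and $\mathrm{let}(z')\le kQ|z|/\gamma$.

Suppose $c_a\sqsubseteq z_I$. If $|I|\ge m$, the image of $I$ has at least $m$ stars. Otherwise $I$ lies inside a window, and its image has at least $k\ell\ge m$ copies of $a$. So $x^{[m]}\sqsubseteq z'$ for all $x\in X$. Property 2.2 now gives $(1+\gamma)|z|\ge\lambda m$. ∎

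**Proof of Theorem 1.3.** For fixed $k$ and $\gamma$, Lemma 5.2 is a polynomial-time reduction. Its gap exceeds $k-\varepsilon$ once $\gamma$ is small enough. ∎

### 5.2 Lower Bound for Disjoint Paths

**Proof of Theorem 1.4.** We follow the reduction of [6], with more finely spaced job lengths. Put $g=1/\gamma$, $a_0=0$, $a_1=1$, and $a_j=\lceil(1+\gamma)a_{j-1}\rceil$ for $j\ge2$. Then

$$a_j-a_{j-1}\ge a_j/(g+1),\qquad a_k\le ge^{k/g}.$$

Let $n_j=\lceil ga_k/a_j\rceil$, so that $ga_k\le n_ja_j\le(g+1)a_k$.

Turn each of the $s$ strings of Lemma 5.2 into a path of jobs. The letter $j$ becomes $n_j$ consecutive pairs. A pair is a skinny job of requirement $1/s$ and length $Fa_j$, followed by a job of requirement 1 and length $\phi$. We use $(\phi,F)=(0,1)$ for the first statement and $(\phi,F)=(1,gs)$ for the second.

In the YES case, run equal letters in parallel along the supersequence. The makespan is at most $(1+\gamma)(g+1)a_kFL$.

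Conversely, take a schedule of makespan $T$, and cut time into phases at the start of every job of requirement 1. Each skinny job lies within one phase, and the skinny jobs of a path lie in distinct phases. Suppose that $N_j$ phases have length at least $Fa_j$. Write down the letter $j$ at every $n_j$-th of these phases.

An occurrence of $j$ in a string uses $n_j$ such phases. So $j$ is written at some phase from the first of them to the last. The written letters, in time order, thus form a common supersequence, of length at most $\sum_jN_j/n_j$. On the other hand,

$$\frac TF\ge\sum_jN_j(a_j-a_{j-1})\ge\frac{g\,a_k}{g+1}\sum_j\frac{N_j}{n_j}.$$

By Lemma 5.2, the scheduling gap is at least $(1-O(\gamma))\,k/g$, where the hidden constant is absolute.

For the first statement, take $k=\lfloor g\ln(t/g)\rfloor$, so that $a_k\le t$. For the second, take $k=\lceil\log^2N\rceil$. Each symbol creates at most $2ga_k$ jobs, so $\ln n\le(1+o(1))k/g$, and the reduction takes quasi-polynomial time. In both cases a small enough $\gamma$ gives the stated ratio. ∎

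## 6 An Algorithm with Matching Approximation Ratio

Dyadic batching is already used in [2, 6, 14]. We include a short analysis only to obtain the constant in Theorem 1.1 when length 0 is allowed.

The *work* of a set of jobs is $\sum_v r_vt_v$. The Next-Fit Decreasing Height algorithm schedules independent jobs within their maximum length plus twice their work [4].

**Proof of the upper bound in Theorem 1.1.** Let $s_v$ be the earliest start time of $v$ when the resource is ignored, and let $\ell=\max_v(s_v+t_v)$. Both $\ell$ and the total work $W$ are lower bounds on the optimum.

Assign a job $v$ of positive length to batch $i$, where $i$ is the integer in $(s_v,s_v+t_v]$ divisible by the highest power of 2. Run batches $1,\dots,\ell$ in order, each by Next-Fit Decreasing Height. Run each job $v$ of length 0 between batches $s_v$ and $s_v+1$, in topological order. This respects all precedence constraints.

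Let $2^e$ be the highest power of 2 dividing $i$. Any $2^{e+1}$ consecutive integers include a multiple of $2^{e+1}$. So every job in batch $i$ has length at most

$$\min\{t,2^{e+1}-1\}\le\sum_{j\ge0:\ 2^j\mid i,\ 2^j\le t}2^j.$$

Summed over $i\le\ell$, each $j$ contributes at most $\ell$. The makespan is therefore at most $(\log t+1)\ell+2W$, which is at most $\log t+3$ times the optimum. ∎

This also recovers the ratio $(1+o(1))\log n$ matched by Theorem 1.2. Scale the longest job to length $n\lceil\log n\rceil$ and round all lengths up, which adds at most $n$ to each of $\ell$ and $W$.

## 7 Conclusions and Open Problems

With one resource, dyadic batching is asymptotically optimal, including its leading constant. For SCS over a fixed alphabet, the periodic supersequence gives the optimal ratio. Both results come from Theorem 3.1, which may be useful for other problems whose best known algorithm ignores most of the input.

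Three questions remain open.

1. Can an $\Omega(\log n)$ lower bound be based on P ≠ NP alone?
2. Does Theorem 1.1 hold for fixed $t$ when all lengths are positive? The usual way of removing jobs of length 0 makes $t_{\max}$ grow with $n$.
3. When requirements are multiples of $1/\mathrm{poly}(n)$, the threshold lies asymptotically between $\ln n$ and $\log_2n$. What is its leading constant?

## References

[1] S. Arora, C. Lund, R. Motwani, M. Sudan, and M. Szegedy. Proof verification and the hardness of approximation problems. *J. ACM* 45(3), 1998.

[2] J. Augustine, S. Banerjee, and S. Irani. Strip packing with precedence constraints and strip packing with release times. *SPAA*, 2006.

[3] R. Bhatia, S. Khuller, and J. Naor. The loading time scheduling problem. *FOCS*, 1995.

[4] E. G. Coffman, M. R. Garey, D. S. Johnson, and R. E. Tarjan. Performance bounds for level-oriented two-dimensional packing algorithms. *SIAM J. Comput.* 9(4), 1980.

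[5] R. Con, D. Doron, and J. Ribeiro. The insertion list-decoding capacity and an improved bound on the deletion list-decoding capacity. arXiv:2607.03989, 2026.

[6] R. Das and H. Sun. Almost tight approximation hardness and online algorithms for resource scheduling. arXiv:2509.01086, 2025. Preliminary version in *SPAA*, 2025.

[7] M. R. Garey and D. S. Johnson. *Computers and Intractability*. Freeman, 1979.

[8] M. R. Garey and R. L. Graham. Bounds for multiprocessor scheduling with resource constraints. *SIAM J. Comput.* 4(2), 1975.

[9] V. Guruswami, B. Haeupler, and A. Shahrasbi. Optimally resilient codes for list-decoding from insertions and deletions. arXiv:1909.10683, 2019.

[10] V. Guruswami, X. Ren, and S. Tang. Inapproximability of unique-machine precedence scheduling for unit-length jobs. arXiv:2607.26590, 2026.

[11] T. Jiang and M. Li. On the approximation of shortest common supersequences and longest common subsequences. *SIAM J. Comput.* 24(5), 1995.

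[12] M. Mastrolilli and O. Svensson. Hardness of approximating flow and job shop scheduling problems. *J. ACM* 58(5), 2011.

[13] C. H. Papadimitriou and M. Yannakakis. Optimization, approximation, and complexity classes. *J. Comput. Syst. Sci.* 43(3), 1991.

[14] L. Perotin, H. Sun, and P. Raghavan. A new algorithm for online scheduling of rigid task graphs with near-optimal competitive ratio. *SPAA*, 2025.
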